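\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Hexp}{Hexp}
\DeclareMathOperator{\vexp}{vexp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Sharp loop space exponents for the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that $p^{n-1}(n-1)!$ annihilates the $p$-torsion in $\pi_*SU(n)$ for every $n$. The previous bound had $p$-adic valuation quadratic in $n$. We also show that the corresponding power map of $\Omega_0^{2n-1}SU(n)_{(p)}$ is null-homotopic. This matches a lower bound of Bousfield and Fisher, and it determines the eventual $H$-space exponent of every simply connected classical simple group at every odd prime. For all complex Stiefel manifolds we determine this exponent up to a logarithmic error, and exactly under a condition on one binomial coefficient. We obtain linear bounds for homotopy exponents at $p=2$ as well.
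\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $\nu$ the $p$-adic valuation. We consider three exponents of a space $X$.
\begin{itemize}
\item The \emph{homotopy exponent} $\exp_p(X)$ is the least $e$ such that $p^e$ kills the $p$-torsion of $\pi_*X$.
\item The \emph{eventual $H$-space exponent} $\Hexp_p(X)$ is the least $e$ such that the $p^e$-th power map of $\Omega_0^dX_{(p)}$ is null-homotopic for some $d\ge1$. The subscript $0$ denotes the base point component.
\item The \emph{$v_1$-periodic exponent} $\vexp_p(X)$ is the least $e$ such that $p^e$ kills $v_1^{-1}\pi_*(X;p)$.
\end{itemize}
For $S^{2i+1}$ and $p$ odd, all three equal $i$, by work of Cohen--Moore--Neisendorfer and Gray \cite{CMN,N,Gray}. This paper treats the classical groups and their Stiefel manifolds, which are iterated sphere bundles.

\subsection*{Previous results}
For $p$ odd, the known lower bounds are linear in $n$:
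\begin{align}
\exp_p SU(n)\ \ge\ \vexp_pSU(n)\ &\ge\ n-1+\nu(\fl{n/p}!),\label{eq:DS}\\
\Hexp_p SU(n)\ &\ge\ n-1+\nu((n-1)!).\label{eq:Fisher}
\end{align}
The first is due to Davis and Sun \cite{DS}, whose bound on $\exp_p$ also holds at $p=2$. The second is due to Fisher \cite{Fi}, who proved a $K$-theoretic conjecture of Bousfield.

The best upper bounds I know of are those of Davis and Theriault \cite{DT}. For $p$ odd they proved $\exp_pSU(n)\le n-1+\nu((n-1)!)$ when $n<p^2+p$. Beyond that range they obtained the quadratic bound
\[
\exp_pSU(n)\le n+p-3+\binom{\fl{\frac{n-2}{p-1}}-p+2}{2}.
\]
For the Stiefel manifold $W_{n,m}=U(n)/U(n-m)$, Beben \cite{Be} proved
$\exp_pW_{n,m}\le n-1+\fl{\frac{m-1}{p-1}}$, with a gain of $1$ in some cases. He assumed that $m\le(p-1)(p-2)$, and that either $2m<n$ or $n\le(p-1)(p-2)$. At $p=2$, adding the exponents of the constituent spheres gives a quadratic bound, which Theriault \cite{Th} improved in low rank.

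\subsection*{New results}

\begin{main}\label{A}
Let $p$ be odd. Let $G$ be $SU(n)$ with $n\ge2$, or one of $Sp(l)$, $Spin(2l+1)$, $Spin(2l+2)$ with $l\ge2$. Let $h$ be the Coxeter number, so $h=n$ in the first case and $h=2l$ otherwise. Put $e=h-1+\nu((h-1)!)$. Then $p^e$ kills the $p$-torsion of $\pi_*G$, the $p^e$-th power map of $\Omega_0^{2h-1}G_{(p)}$ is null-homotopic, and
\[
\Hexp_p(G)=h-1+\nu((h-1)!).
\]
\end{main}

For example, the known range $114\le\exp_3SU(100)\le1228$ becomes $114\le\exp_3SU(100)\le147$, and $\Hexp_3SU(100)=147$.

Davis and Sun \cite[\S2]{DS} single out the question of whether the homotopy exponent of $SU(n)$ agrees, or almost agrees, with its $v_1$-periodic exponent. Davis conjectures equality. Theorem~\ref{A} and \eqref{eq:DS} give
\[
0\le \exp_pSU(n)-\vexp_pSU(n)\le\fl{(n-1)/p},
\]
so the two agree within a factor $1+1/p$ for all $n$.

The next theorem removes all restrictions on $n$ and $m$ from Beben's bound. It also shows that, as a bound on $\Hexp_p$, it is essentially sharp.

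\begin{main}\label{B}
Let $p$ be odd and $0<m<n$. Put $k=\fl{\frac{m-1}{p-1}}$ and $e=n-1+\min\{k,\nu((n-1)!)\}$. Then $p^e$ kills the $p$-torsion of $\pi_*W_{n,m}$, and the $p^e$-th power map of $\Omega_0^{2n-1}(W_{n,m})_{(p)}$ is null-homotopic. Moreover
\[
n-1+k-\nu\binom{n+k-1}{k}\ \le\ \Hexp_pW_{n,m}\ \le\ n-1+k .
\]
The two sides differ by at most $\log_p(n+k-1)$, and they agree if $p\nmid\binom{n+k-1}k$.
\end{main}

\begin{main}\label{C}
Let $p$ be any prime, including $2$, and let $0<m<n$. Then $\exp_pW_{n,m}<9n/2$. The Stiefel manifolds of $m$-frames in $\mathbb R^n$ and $\mathbb H^n$, and the group $Sp(n)$, satisfy $\exp_p<9n$. In particular the $2$-primary exponents of $SU(n)$, $SO(n)$ and $Sp(n)$ are $O(n)$.
\end{main}

Finally we show that \eqref{eq:DS} is optimal for $\vexp_p$ up to a logarithm. The previous general upper bound was $(n-1)\bigl(1+\frac1{p-1}+\frac1{(p-1)^2}\bigr)$, from \cite{Da}.

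\begin{main}\label{D}
For $p$ odd and $n\ge2$, $\ \vexp_pSU(n)\le n+\nu(\fl{(n-1)/p}!)+\fl{\log_p(n-1)}$.
\end{main}

Thus $\Hexp_pSU(n)-\vexp_pSU(n)=n/p+O(\log n)$, in contrast with the case of spheres. We do not determine $\exp_pSU(n)$ exactly, and Davis's conjecture remains open. For large $n$ it cannot be proved by showing that a power map is null-homotopic: Theorem~\ref{A} is the best bound obtainable in that way.

\subsection*{Method}
The arguments of \cite{DT,Be} add one sphere at a time, and in high rank the losses accumulate. We instead let an unstable Adams operation act on the whole tower of sphere bundles. It has a different eigenvalue on each sphere. Lagrange interpolation then replaces the sum of the losses by a maximum. Unstable Adams operations were used by Wilkerson \cite{Wi} to split Lie groups according to eigenvalues modulo $p$. Here we use the $p$-adic distances between the eigenvalues.

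\section{An interpolation lemma}

Let $\rho_{c+1},\dots,\rho_n\in\Z_p$ be distinct. Put
\[
f_i^-(T)=\prod_{c<j<i}(T-\rho_j),\qquad f_i^+(T)=\prod_{i<j\le n}(T-\rho_j),\qquad f_i=f_i^-f_i^+,
\]
and let $\alpha_i=\nu(f_i^-(\rho_i))$ and $\beta_i=\nu(f_i^+(\rho_i))$. Lagrange's formula says that
\begin{equation}\label{eq:Lag}
1=\sum_{c<i\le n}\frac{f_i(T)}{f_i(\rho_i)}\qquad\text{in }\Q_p[T].
\end{equation}

\begin{lemma}\label{lem:int}
Let $M$ be a $\Z_p$-module with an endomorphism $\psi$ and a $\psi$-invariant filtration $0=M_c\subset\dots\subset M_n=M$. Suppose that for each $c<i\le n$ there are a submodule $S_i\subset M$ and integers $e_i,u_i\ge0$ such that
\begin{enumerate}
\item[(a)] $(\psi-\rho_i)M_i\subset M_{i-1}$;
\item[(b)] $p^{u_i}M_i\subset S_i+M_{i-1}$;
\item[(c)] $(\psi-\rho_i)S_i=0$ and $p^{e_i}S_i=0$.
\end{enumerate}
Then $p^eM=0$, where $e=\max_i\bigl(u_i+\beta_i+\max\{\alpha_i,e_i\}\bigr)$.
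\end{lemma}

\begin{proof}
By (a), $f_i^+(\psi)M\subset M_i$ and $f_i^-(\psi)M_{i-1}=0$. Hence, by (b) and (c),
\[
p^{u_i}f_i(\psi)M\subset f_i^-(\psi)(S_i+M_{i-1})=p^{\alpha_i}S_i .
\]
The number $p^e/f_i(\rho_i)$ has valuation $e-\alpha_i-\beta_i\ge u_i$. So it lies in $\Z_p$, and
\[
\frac{p^e}{f_i(\rho_i)}\,f_i(\psi)M\subset p^{e-\beta_i-u_i}S_i=0 .
\]
Multiplying \eqref{eq:Lag} by $p^e$ gives an identity in $\Z_p[T]$. Evaluating it at $\psi$ gives $p^eM=0$.
\end{proof}

\section{Adams operations on Stiefel manifolds}\label{sec:adams}

From now on spaces are $p$-completed. This does not change the $p$-torsion in their homotopy groups. The iterated loop spaces in Theorems~\ref{A} and~\ref{B} have finite homotopy groups, so for them $p$-completion agrees with $p$-localization.

If $p$ is odd, let $r$ be a positive integer that is a primitive root modulo $p^2$. If $p=2$, let $r=5$. Put $D(j)=\sum_{a=1}^j\nu(r^a-1)$.

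For $p$ odd, $\nu(r^a-1)$ is $1+\nu(a)$ if $p-1$ divides $a$, and is $0$ otherwise. So $D(j)=b+\nu(b!)\le 2b$, where $b=\fl{j/(p-1)}$. For $p=2$ we have $D(j)=2j+\nu(j!)$. Therefore
\begin{equation}\label{eq:D}
D(j)\le j\quad(p\text{ odd}),\qquad\qquad D(j)\le3j\quad(p=2).
\end{equation}

\subsection{The action}
Let $G_i$ be one of the sequences $U(i)$ ($i\ge0$), $Sp(i)$ ($i\ge0$) or $SO(i)$ ($i\ge1$), and let $B_i=(BG_i)^\wedge_p$. We use Sullivan's unstable Adams operations \cite{Su}; see also \cite{Fr2}.
\begin{quote}
There are maps $\psi\colon B_i\to B_i$ that commute up to homotopy with the maps $B_i\to B_{i+1}$ and act on $H^{2j}(B_i;\Z_p)\otimes\Q$ as multiplication by $r^j$.
\end{quote}
The compatibility holds because all these maps are induced by one Galois automorphism, acting on \'etale homotopy types. Indeed, the corresponding algebraic groups and their inclusions are defined over $\Q(\sqrt{-1})$, and the groups are split over that field. One takes an automorphism fixing $\sqrt{-1}$ that acts by $r$ on $H^2(B\mathbb G_m;\Z_p)$.

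The $B_i$ are simply connected. Replace the maps $B_i\to B_{i+1}$ by inclusions of pointed CW complexes, the first of which is a point. By homotopy extension we may arrange inductively that $\psi$ commutes strictly with these inclusions. For $a\le b$ put
\[
X(a,b)=\operatorname{hofib}(B_a\to B_b)\simeq(G_b/G_a)^\wedge_p .
\]
Then $\psi$ acts on every $X(a,b)$, and the fibre sequences
\[
X(a,b)\longrightarrow X(a,d)\longrightarrow X(b,d)\qquad(a\le b\le d)
\]
are equivariant.

\emph{Until Section~\ref{sec:two} we assume that $p$ is odd and $G_i=U(i)$.} Thus $X(n-m,n)=W_{n,m}$, and we have equivariant fibre sequences
\begin{equation}\label{eq:fib}
X(c,i-1)\longrightarrow X(c,i)\xrightarrow{\ \pr\ }X(i-1,i)=S^{2i-1}.
\end{equation}
The fundamental class of $X(i-1,i)$ transgresses to the $i$-th Chern class in $B_i$, up to sign. Hence $\psi$ has degree $r^i$ on this sphere.

\subsection{Reduction to eigensections}
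Fix $n\ge2$. A \emph{test functor} is one of the following functors from pointed spaces to abelian groups:
\begin{itemize}
\item $F(X)=$ the torsion subgroup of $\pi_tX$, for some $t\ge2$;
\item $F(X)=[A,\Omega^{2n-1}X]_*$, for some connected pointed CW complex $A$.
\end{itemize}
For $1\le c<i\le n$, a test functor has the following three properties.

\smallskip
\noindent\textbf{(F1)} \emph{The sequence $F(X(c,i-1))\to F(X(c,i))\to F(S^{2i-1})$ is exact.}
This is clear for functors of the second kind. For the first kind it suffices that $\pi_tX(c,i-1)\to\pi_tX(c,i)$ have finite kernel. The kernel is a quotient of $\pi_{t+1}S^{2i-1}$, which is finite unless $t=2i-2$. In that case $\pi_tX(c,i-1)$ is itself finite.

\smallskip
\noindent\textbf{(F2)} \emph{$p^{i-1}F(S^{2i-1})=0$.}
By \cite{CMN}, and \cite{N} for $p=3$, the number $p^{i-1}$ kills the $p$-torsion of $\pi_*S^{2i-1}$, and the $p^{i-1}$-th power map of $\Omega_0^{2i-1}S^{2i-1}$ is null-homotopic.

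\smallskip
\noindent\textbf{(F3)} \emph{A self-map of $S^{2i-1}$ of positive integer degree $d$ induces multiplication by $d$ on $F(S^{2i-1})$.}
At an odd prime $S^{2i-1}$ is an $H$-space, and the map is homotopic to a $d$-th power map.

\smallskip
By (F1), (F2) and induction, each $F(X(c,i))$ is killed by some power of $p$. In particular it is a $\Z_p$-module.

\begin{definition}
An \emph{eigensection of degree $p^u$} of $X(c,i)$ is a class $\gamma\in\pi_{2i-1}X(c,i)$ such that $\pr\circ\gamma$ has degree $p^u$ and $\psi_*\gamma=r^i\gamma$.
\end{definition}

\begin{proposition}\label{prop:red}
Let $1\le c<n$. Suppose that for every $c<i\le n$ the space $X(c,i)$ has an eigensection of degree $p^{u_i}$ with $u_i\le u$. Then $p^{n-1+u}$ kills the torsion of $\pi_*X(c,n)$, and the $p^{n-1+u}$-th power map of $\Omega_0^{2n-1}X(c,n)$ is null-homotopic.
\end{proposition}

\begin{proof}
Let $F$ be a test functor and $M=F(X(c,n))$. Let $M_i\subset M$ be the image of $F(X(c,i))$. Let $\gamma_i$ be the given eigensection of $X(c,i)$, and let $S_i\subset M$ be the image of $F(S^{2i-1})$ under $\gamma_i$. We check the hypotheses of Lemma~\ref{lem:int} with $\rho_i=r^i$ and $e_i=i-1$.

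Let $x\in F(X(c,i))$. By (F3), both
\[
\psi_*x-r^ix\qquad\text{and}\qquad p^{u_i}x-\gamma_{i*}\pr_*x
\]
lie in the kernel of $\pr_*$. By (F1) they come from $F(X(c,i-1))$. This gives (a) and (b). The map $\psi\circ\gamma_i$ is homotopic to $\gamma_i$ precomposed with a map of degree $r^i$. So (F3) and (F2) give (c).

By \eqref{eq:D}, we have $\alpha_i=D(i-c-1)\le i-1$ and $\beta_i=D(n-i)\le n-i$. Hence
\[
u_i+\beta_i+\max\{\alpha_i,e_i\}\le u+(n-i)+(i-1)=n-1+u ,
\]
and $p^{n-1+u}M=0$. Test functors of the first kind give the first assertion. For the second, take $A=\Omega_0^{2n-1}X(c,n)$ and consider the class of the identity map.
\end{proof}

\section{The classical groups}

\begin{lemma}\label{lem:Bott}
For $0\le c<i$, the space $X(c,i)$ has an eigensection of degree $p^{\nu((i-1)!)}$.
\end{lemma}

\begin{proof}
By Bott \cite{Bott}, $\pi_{2i-1}U(i)\cong\Z$, and a generator projects to a map $S^{2i-1}\to S^{2i-1}$ of degree $\pm(i-1)!$. So $\pr_*$ embeds $\pi_{2i-1}X(0,i)\cong\Z_p$ equivariantly in $\pi_{2i-1}S^{2i-1}$. It follows that $\psi$ acts on $\pi_{2i-1}X(0,i)$ by $r^i$, and a suitable generator is an eigensection of the stated degree. Compose it with the equivariant map $X(0,i)\to X(c,i)$.
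\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We have $SU(n)\cong U(n)/U(1)$. Proposition~\ref{prop:red} with $c=1$, together with Lemma~\ref{lem:Bott}, gives the upper bounds for $SU(n)$. The lower bound is \eqref{eq:Fisher}, which we also rederive in Section~\ref{sec:lower}.

Let $\tau(g)=J\bar gJ^{-1}$ be the involution of $SU(2l)$ with fixed group $Sp(l)$, and let $Y=SU(2l)/Sp(l)$. By Harris \cite{Ha}, the inclusion of $Sp(l)$ and the map $Y\to SU(2l)$, $[g]\mapsto g\tau(g)^{-1}$, multiply to give an equivalence
\[
Sp(l)\times Y\simeq SU(2l)
\]
at odd primes. This gives the upper bounds for $Sp(l)$.

For the lower bound, let $F$ be a test functor for $n=2l$. On the summand $F(Y)$ of $F(SU(2l))$ the involution $\tau$ acts by $-1$, because it sends $g\tau(g)^{-1}$ to its inverse. On the other hand, $\tau$ is homotopic to complex conjugation, which covers a map of degree $(-1)^{2l}=1$ on $S^{4l-1}$. So $\pr_*F(Y)=0$, and by (F1) the group $F(Y)$ lies in the image of $F(SU(2l-1))$. Thus
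\[
\Hexp_pY\le 2l-2+\nu((2l-2)!)<\Hexp_pSU(2l).
\]
The exponent of a product is the maximum of the exponents of its factors. Therefore $\Hexp_pSp(l)=\Hexp_pSU(2l)$.

Finally, at odd primes $Spin(2l+1)\simeq Sp(l)$ and $Spin(2l+2)\simeq Spin(2l+1)\times S^{2l+1}$ \cite{Ha,Fr1}. The extra sphere has exponent $l\le 2l-1$ and dimension at most $4l-1$, so it changes nothing.
\end{proof}

\section{The upper bound for Stiefel manifolds}

We now construct eigensections whose degree depends only on $i-c$. Put $q=2(p-1)$.

We use the unstable Adams spectral sequence \cite{BK,HM2}. Let $X$ be the $p$-completion of a simply connected space of finite type. There is a natural spectral sequence of $\Fp$-vector spaces $E_j^s(X;t)$, with differentials $d_j\colon E_j^s(X;t)\to E_j^{s+j}(X;t-1)$. It converges to a natural filtration of $\pi_tX$:
\[
E_\infty^s(X;t)=\Fil^s/\Fil^{s+1},\qquad \Fil^0=\pi_tX,\qquad\textstyle\bigcap_s\Fil^s=0 .
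\]
If $H^*(X;\Fp)$ is the free unstable algebra on an unstable module $N$, then
\[
E_2^s(X;t)=\Ext_{\mathcal U}^s(N,\Sigma^{t+s}\Fp)
\]
naturally in $N$, where $\mathcal U$ is the category of unstable modules.

For an odd sphere $S^d$, the groups $E_2^s(S^d;t)$ vanish for $t<d$. Also $E_2^s(S^d;d)=E_\infty^s(S^d;d)=\Fp$, and this group detects the maps of degree $p^s$ times a unit.

\subsection{A vanishing line}
The following lemma is in the spirit of \cite{HM1}. We include a proof because we need the precise intercept.

\begin{lemma}\label{lem:van}
If $b\ge2$ and $0<\sigma<qs-2$, then $E_2^s(S^{2b+1};2b+1+\sigma)=0$.
\end{lemma}

\begin{proof}
We recall the standard facts about the lambda algebra $\Lambda$; see \cite{HM1} and \cite[Ch.~3, \S3]{Ra}. It is a differential algebra bigraded by length $s$ and stem $\sigma$. Its generators $\lambda_a$ ($a\ge1$) and $\mu_a$ ($a\ge0$) have length $1$ and stems $qa-1$ and $qa$ respectively. The differential has bidegree $(1,-1)$.

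The unit and the admissible monomials with first index at most $b$ span a subcomplex $\Lambda(2b+1)$, and $H^{s,\sigma}\Lambda(2b+1)$ is the group in the statement. In stem $0$ this cohomology has basis $\{\mu_0^s\}$. For $Q_a=\Lambda(2a+1)/\Lambda(2a-1)$ there is a short exact sequence of complexes
\[
0\to\lambda_a\Lambda(2pa-1)\to Q_a\to\mu_a\Lambda(2pa+1)\to0,
\]
and $d(\mu_a\mu_0^j)=\pm\lambda_a\mu_0^{j+1}$ in $Q_a$. Finally, $H^{s,\sigma}\Lambda$ is the stable Adams $E_2$-term, which vanishes for $0<\sigma<qs-2$ (\cite{Li}, \cite[Ch.~3, \S4]{Ra}).

We argue by induction on $s$, for all $b\ge2$ at once. Let $0<\sigma<qs-2$. The complex $\Lambda/\Lambda(2b+1)$ is filtered with quotients $Q_a$ for $a>b$. By the stable vanishing line it therefore suffices to show that $H^{s-1,\sigma+1}Q_a=0$ for all $a\ge3$.

If $s\le2$, this holds because $Q_a$ is zero in stems below $3q-1$. If $s\ge3$, consider the exact sequence
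\[
H^{s-2,\,\sigma+2-qa}\Lambda(2pa-1)\to H^{s-1,\sigma+1}Q_a\to H^{s-2,\,\sigma+1-qa}\Lambda(2pa+1).
\]
Both outer stems are less than $qs-3q<q(s-2)-2$. By induction, each outer group either vanishes, or lies in stem $0$ and is spanned by $\mu_0^{s-2}$. The first map is zero because $\lambda_a\mu_0^{s-2}=\pm d(\mu_a\mu_0^{s-3})$. The second is zero because the connecting homomorphism sends $\mu_0^{s-2}$ to $\pm\mu_0^{s-1}\ne0$. So the middle group vanishes.
\end{proof}

\subsection{Eigensections of small degree}

\begin{proposition}\label{prop:eig}
Let $2\le c<i$ and $\kappa=\fl{\frac{i-c-1}{p-1}}$. Then $X(c,i)$ has an eigensection of degree $p^\kappa$.
\end{proposition}

\begin{proof}
Write $X_j=X(c,j)$. The equivariant map $\Omega B_i=X(0,i)\to X_i$ identifies $H^*(X_i;\Fp)$ with the exterior algebra on $x_{c+1},\dots,x_i$. Here $x_j$, of degree $2j-1$, is the cohomology suspension of the $j$-th Chern class. Hence $\psi^*x_j=r^jx_j$.

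The $x_j$ span an unstable module $N_i$, and $H^*(X_i;\Fp)$ is the free unstable algebra on $N_i$. The exact sequence $0\to\Sigma^{2i-1}\Fp\to N_i\to N_{i-1}\to0$ gives an equivariant long exact sequence
\begin{equation}\label{eq:LES}
E_2^s(X_{i-1};t)\to E_2^s(X_i;t)\to E_2^s(S^{2i-1};t)\to E_2^{s+1}(X_{i-1};t-1).
\end{equation}
On all these groups $\psi^{p-1}=1$, so $\psi$ is diagonalizable. By iteration, $E_2^s(X_{i-1};t)$ is filtered by subquotients of the groups $E_2^s(S^{2j-1};t)$ for $c<j<i$, and $\psi$ acts on the $j$-th of these by $r^j$. Since $c\ge2$, Lemma~\ref{lem:van} applies to all these spheres.

We claim that for $s>\kappa$:
\begin{enumerate}
\item[(i)] $E_2^s(X_{i-1};2i-2)=0$ and $E_2^s(X_i;2i-2)=0$;
\item[(ii)] the $r^i$-eigenspace of $E_2^s(X_i;2i-1)$ injects into $E_2^s(S^{2i-1};2i-1)$.
\end{enumerate}
For (i), the sphere $S^{2j-1}$ with $j<i$ contributes in stem $\sigma=2(i-j)-1>0$. We have $i-j\le i-c-1\le(\kappa+1)(p-1)-1$, so $\sigma\le q(\kappa+1)-3<qs-2$. The top sphere contributes nothing in degree $2i-2$.

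For (ii), only spheres with $j\equiv i\pmod{p-1}$ contribute to the $r^i$-eigenspace of $E_2^s(X_{i-1};2i-1)$. They do so in stems $0<2(i-j)\le q\kappa<qs-2$. So that eigenspace is zero, and \eqref{eq:LES} gives (ii).

Let $P=\pi_{2i-1}X_i$. By (i) and \eqref{eq:LES}, the generator of $E_2^\kappa(S^{2i-1};2i-1)$ lifts to $E_2^\kappa(X_i;2i-1)$. By (i) again, the lift is a permanent cycle. After rescaling by a unit we obtain $\gamma\in\Fil^\kappa P$ such that $\pr\circ\gamma$ has degree $p^\kappa$.

Since $P$ is a finitely generated $\Z_p$-module, it has a Fitting decomposition $P=P'\oplus P''$. The operator $\psi-r^i$ is topologically nilpotent on $P'$ and invertible on $P''$. The projections are polynomials in $\psi$, so they preserve the filtration. Also $\pr_*P''=0$, because $\pr_*(\psi-r^i)=0$. We may therefore assume that $\gamma\in\Fil^\kappa P'$.

As $\psi$ is diagonalizable on $E_\infty$, it acts on each $\Fil^sP'/\Fil^{s+1}P'$ by $r^i$. Thus
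\[
z=(\psi-r^i)\gamma\in\Fil^{\kappa+1}P',\qquad \pr_*z=0 .
\]
Suppose $z\ne0$. Then $z$ is detected in some filtration $s>\kappa$ by a nonzero permanent cycle, which we may choose in the $r^i$-eigenspace of $E_2^s(X_i;2i-1)$. By (ii), this cycle has nonzero image in $E_2^s(S^{2i-1};2i-1)=E_\infty^s(S^{2i-1};2i-1)$. That contradicts $\pr_*z=0$. So $z=0$, and $\gamma$ is an eigensection.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{B}]
Let $c=n-m$. By Lemma~\ref{lem:Bott}, Proposition~\ref{prop:red} applies with $u=\nu((n-1)!)$. If $c\ge2$, it also applies with $u=k$, by Proposition~\ref{prop:eig}. If $c=1$, then $\nu((n-1)!)\le\fl{\frac{n-2}{p-1}}=k$, so there is nothing more to prove.
\end{proof}

\section{The lower bound for Stiefel manifolds}\label{sec:lower}

We use Bousfield's functor $\Phi$ from pointed spaces to $K(1)$-local spectra, and the following results from \cite{B1,B2}.
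\begin{itemize}
\item $\Phi$ preserves fibre sequences, and $\Phi\Omega_0^dX\simeq\Sigma^{-d}\Phi X$. Under this equivalence the $p^e$-th power map induces $p^e$ times the identity.
\item For $p$ odd, $K^0(\Phi SU(n);\Z_p)=0$. The natural $v_1$-stabilization homomorphism identifies $K^{-1}(\Phi SU(n);\Z_p)$ with the cokernel of $\theta=\psi^p/p$ on the primitives of $K^{-1}(SU(n);\Z_p)$.
\end{itemize}
Here $\psi^p$ is the $K$-theory operation. Restriction to $\Sigma\mathbb CP^{n-1}$ identifies these primitives, compatibly in $n$, with
\[
L_n=z\Z_p[[z]]/(z^n),\qquad(\theta f)(z)=f(\varphi(z)),\qquad\varphi(z)=(1+z)^p-1 .
\]

Let $c=n-m$ and $L=\ker(L_n\to L_c)=z^c\Z_p[[z]]/(z^n)$. Apply $\Phi$ to the fibration $SU(c)\to SU(n)\to W_{n,m}$. Since $\theta$ is injective on $L_c$, the snake lemma gives
\[
K^{-1}(\Phi W_{n,m};\Z_p)\cong\ker(L_n/\theta L_n\to L_c/\theta L_c)\cong L/\theta L .
\]
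So if $e=\Hexp_pW_{n,m}$, then $p^eL\subset\theta L$.

The operator $\theta$ is an automorphism of $\Q_p[[z]]$ that preserves the $z$-adic filtration. Write $[z^j]$ for the coefficient of $z^j$. It follows that
\begin{equation}\label{eq:integral}
p^e\,[z^{n-1}]\,\theta^{-1}f\in\Z_p\qquad\text{for all }f\in z^c\Z_p[[z]].
\end{equation}
Write $\varphi=pz\eta+z^p$ with $\eta\in1+z\Z[z]$. Put $w=z^{p-1}/\eta$, so that $\varphi=pz\eta\,(1+w/p)$. Let $\epsilon=(1+z)^{p-1}\eta^{-n}$, a unit of $\Z_p[[z]]$. Formal residues are invariant under the substitution $z\mapsto\varphi(z)$, so
\[
[z^{n-1}]\,\theta^{-1}f=\operatorname{Res}\frac{f(z)\varphi'(z)}{\varphi(z)^n}\,dz
=p^{1-n}\,[z^{n-1}]\bigl(f\epsilon\,(1+w/p)^{-n}\bigr).
\]
Take $f=z^j\epsilon^{-1}$ in \eqref{eq:integral}, for $c\le j\le n-1$. We find that the series
\[
p^{e+1-n}(1+w/p)^{-n}=\sum_{a\ge0}(-1)^ap^{e+1-n-a}\binom{n+a-1}{a}w^a
\]
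has integral coefficients in degrees at most $m-1$. Each $w^a$ is an integral series with leading term $z^{a(p-1)}$. By induction on $a$, the coefficient of $w^a$ is therefore integral whenever $a(p-1)\le m-1$. Taking $a=k$ gives
\[
e\ge n-1+k-\nu\binom{n+k-1}{k}.
\]
By Kummer's theorem, $\nu\binom{n+k-1}k\le\log_p(n+k-1)$. This completes the proof of Theorem~\ref{B}. \qed

\medskip
When $m=n-1$ we have $pk<n+k-1<pk+p$. Hence $\nu((n+k-1)!)=k+\nu(k!)$, and so $k-\nu\binom{n+k-1}k=\nu((n-1)!)$. This recovers Fisher's bound \eqref{eq:Fisher}.

\section{All primes: proof of Theorem~\ref{C}}\label{sec:two}

Now $p$ is arbitrary, and $G_i$ is any of the three sequences of Section~\ref{sec:adams}. The fundamental groups in question have torsion of order at most $2$, so we may fix $t\ge2$. Let $F(X)$ be the torsion subgroup of $\pi_tX$. It is a $\Z_p[T]$-module, with $T$ acting by $\psi$. As in (F1), we have the following principle.
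\begin{quote}
$(*)$ Let $X'\to X\to X''$ be an equivariant fibre sequence such that $\pi_tX'\to\pi_tX$ has finite kernel. If ideals $I'$ and $I''$ kill $F(X')$ and $F(X'')$ respectively, then $I'I''$ kills $F(X)$.
\end{quote}

Define ideals of $\Z_p[T]$ by
\[
J_j=\bigl(p^{\lceil3(j-1)/2\rceil},\ T-r^j\bigr),\qquad I_N=J_1J_2\cdots J_N .
\]
Use \eqref{eq:Lag} with the nodes $r,r^2,\dots,r^N$. The ideal $I_N$ contains $p^{\lceil3(j-1)/2\rceil}f_j(T)$ for each $j$. By \eqref{eq:D},
\[
\nu(f_j(r^j))=D(j-1)+D(N-j)\le3(N-1).
\]
Hence
\begin{equation}\label{eq:ideal}
p^e\in I_N\qquad\text{for }e=\lceil3(N-1)/2\rceil+3(N-1)<9N/2 .
\end{equation}

\emph{Odd spheres.} If $\psi$ has degree $r^j$ on $S^{2j-1}$, then $J_j$ kills the torsion of $\pi_*S^{2j-1}$. For $p$ odd this follows as in (F2) and (F3). For $p=2$, the bound $2^{\lceil3(j-1)/2\rceil}$ is Selick's theorem \cite{Se}. Moreover, on an odd sphere Hilton's formula \cite[\S6]{Hi} reads
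\[
(d\iota)\circ x=dx+\tbinom d2\bigl([\iota,\iota]\circ H(x)\bigr),
\]
and $[\iota,\iota]\circ H(x)$ has order at most $2$. Since $5^j\equiv1\pmod4$, a map of degree $5^j$ induces multiplication by $5^j$.

\emph{The complex and quaternionic cases.} Applying $(*)$ to \eqref{eq:fib} shows that $I_n$ kills $F(W_{n,m})$. For $G_j=Sp(j)$ we have $X(j-1,j)=S^{4j-1}$, on which $\psi$ has degree $r^{2j}$ by transgression. The same argument shows that $I_{2n}$ kills $F(Sp(n)/Sp(c))$ for $0\le c<n$. Now apply \eqref{eq:ideal}.

\emph{The real case.} The map $\psi$ has degree $r^j$ on both $X(2j-1,2j)=S^{2j-1}$ and $X(2j,2j+1)=S^{2j}$. Indeed, the Euler class of $BSO(2j)$ is the transgression of the fundamental class of the first sphere, and it restricts to twice that of the second.

Consider James's exact sequence \cite{Ja}
\[
\pi_{t-1}S^{2j-1}\xrightarrow{E}\pi_tS^{2j}\xrightarrow{H}\pi_tS^{4j-1}.
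\]
It is equivariant for maps of degrees $r^j$, $r^j$ and $r^{2j}$, and $E$ has finite kernel. So $J_jJ_{2j}$ kills $F(S^{2j})$.

It follows that $J_j^2J_{2j}$ kills $F(X(2j-1,2j+1))$. For $t\ne2j-1$, apply $(*)$ to $S^{2j-1}\to X(2j-1,2j+1)\to S^{2j}$. For $t=2j-1$ the group is $\Z/2\otimes\Z_p$, which is killed by $J_{2j}$.

Now let $1\le c<n$. List $c$, $n$ and the odd integers between them as $c=i_0<i_1<\dots<i_l=n$. Each interval $[i_{a-1},i_a]$ contains exactly one even integer $2j$, and different intervals contain different ones. By the above, $J_j^2J_{2j}$ kills $F(X(i_{a-1},i_a))$.

The fibre sequence
\[
X(c,i_{a-1})\to X(c,i_a)\to X(i_{a-1},i_a)
\]
satisfies the hypothesis of $(*)$. For $a=1$ its fibre is contractible. For $a>1$ the integer $i_{a-1}$ is odd, so $SO(i_{a-1})\to SO(i_a)$ is injective on rational homotopy. The boundary map of the displayed sequence factors through that of $SO(i_{a-1})\to SO(i_a)\to X(i_{a-1},i_a)$, and so it has finite image.

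Thus $F(SO(n)/SO(c))$ is killed by $\prod_{j\le n/2}J_j^2J_{2j}$. This ideal contains $I_{\fl{n/2}}^2I_n$, which by \eqref{eq:ideal} contains $p^e$ for some $e<9n$. \qed

\section{The $v_1$-periodic exponent: proof of Theorem~\ref{D}}

Let $p$ be odd, and let $S(\ell,j)$ denote the Stirling numbers of the second kind. We use Davis's computation (\cite{Da}; see also \cite[\S2]{DS}). The groups $v_1^{-1}\pi_{2\ell}SU(n)$ and $v_1^{-1}\pi_{2\ell-1}SU(n)$ have the same order. This order is periodic in $\ell$, and for large $\ell$ it equals $p^{e(\ell)}$, where
\[
e(\ell)=\min_{j\ge n}\nu\bigl(j!\,S(\ell,j)\bigr).
\]
Put $N=n-1$, $v=\nu(\fl{N/p}!)$, $\delta=1+\fl{\log_pN}$ and $e=\min\{e(\ell),\ell\}$. Since $\ell$ may be taken arbitrarily large, it suffices to prove $e\le N+v+\delta$. We may assume $e\ge1$.

Since $x^\ell=\sum_jj!\,S(\ell,j)\binom xj$, the polynomial
\[
R(x)=\sum_{j\le N}j!\,S(\ell,j)\binom xj=\sum_{i=0}^Nb_ix^i\in\Q[x]
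\]
satisfies $R(x)\equiv x^\ell\pmod{p^e}$ for all integers $x$. So $R(rx)-r^\ell R(x)$ takes values in $p^e\Z$ on the integers. It is therefore $p^e$ times an integral combination of the $\binom xj$ with $j\le N$.

In the numerator of $\binom{px}j$, at least $\fl{j/p}$ of the linear factors are divisible by $p$. Also $\nu(j!)=\fl{j/p}+\nu(\fl{j/p}!)$. Hence for $j\le N$ all coefficients of $\binom{px}j$ have valuation at least $-v$. Substituting $px$ for $x$ in $R(rx)-r^\ell R(x)$ gives
\[
\nu(b_ip^i)+\nu(r^i-r^\ell)\ge e-v\qquad(0\le i\le N).
\]

Choose $i_0\in\{0,\dots,N\}$ maximizing $\nu(r^{i_0}-r^\ell)$. For $i\ne i_0$ we have $\nu(r^i-r^\ell)\le\nu(r^i-r^{i_0})\le\delta$, and so
\[
\nu(b_ip^i)\ge e-v-\delta .
\]
The same inequality holds for $i=i_0$, because $\sum_ib_ip^i=R(p)\equiv p^\ell\equiv0\pmod{p^e}$.

Finally, $\sum_ib_i=R(1)\equiv1\pmod p$, so some $b_i$ has $\nu(b_i)\le0$. For this $i$ we get $e-v-\delta\le i\le N$, as required. \qed

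\medskip
The bound is sometimes attained. For $p=3$ and $n=24,25,26,27$ it gives $28,29,30,31$, which are the exact values tabulated in \cite[\S2]{DS}.

\end{document}
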